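\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\orb}{\mathbb{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Abar}{\bar{A}}
\newcommand{\Est}{E_{\mathrm{st}}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Spec}{\operatorname{Spec}}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
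\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title{Mirror symmetry for covers of special nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the mirror symmetry for special nilpotent orbits of types $B$ and $C$ proposed by Fu, Ruan and Wen. For every Springer dual pair of special orbits in $\fso_{2n+1}$ and $\fsp_{2n}$, we give a perfect pairing between their Lusztig canonical quotients. We show that the affinizations of the covers attached to a subgroup and to its annihilator have the same stringy $E$-function. These mirror pairs are preserved by parabolic induction, and they account for every equivariant cover of every rigid special orbit. The theorem follows from a finite Fourier transform relating $p$-adic nilpotent orbital integrals on the two Lie algebras. We obtain this transform by inducing up to a quasi-distinguished orbit and degenerating the non-standard fundamental lemma.
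\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and goals}

The Langlands dual Lie algebras $\fso_{2n+1}$ and $\fsp_{2n}$ have the same Weyl group. Through the Springer correspondence, a special representation of this group determines special nilpotent orbits $\orb_B\subset\fso_{2n+1}$ and $\orb_C\subset\fsp_{2n}$, which are called \emph{Springer dual}. They have the same dimension, and their canonical quotients $\Abar(\orb_B)$ and $\Abar(\orb_C)$ have the same order. Lusztig \cite{Lu97} showed that their special pieces have equally many points over finite fields. In physics, such pairs appear in the $S$-duality of surface operators \cite{GW10}.

Fu, Ruan and Wen \cite{FRW24} proposed to view Springer duality as a mirror symmetry, measured by Batyrev's stringy $E$-function $\Est$. They found that the two orbit closures need not have the same stringy $E$-function, and conjectured that equality is restored on suitable finite covers. We paraphrase their proposal as follows.

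\medskip
\noindent\emph{Every Springer dual pair of special orbits has a pair of finite covers whose affinizations have the same stringy $E$-function and whose degrees multiply to the order of the canonical quotient. Such pairs can be chosen compatibly with parabolic induction.}
\medskip

They proved this for Richardson orbits. There the covers have crepant resolutions $T^*(G/P)$, so the stringy $E$-functions depend only on Weyl groups. In general no crepant resolution exists, and $\Est$ is a rational function which need not be a polynomial.

The goal of this article is to prove the statement for all special orbits. In fact, we find a mirror for \emph{every} cover defined by a subgroup of the canonical quotient.

\subsection{Summary of approach}

The varieties we study also appear in Yu's work on special unipotent representations \cite{Yu26}. Building on \cite{JLSY26}, Yu replaces the closure of a special orbit $\orb$ by the affinizations $X_F$ of the covers attached to subgroups $F\subset\Abar(\orb)$. He then concentrates on the duals of quasi-distinguished orbits, for which $\Abar(\orb)$ is the whole fundamental group. We use the same varieties $X_F$, and the triangular orbits below are also duals of quasi-distinguished orbits. Where \cite{Yu26} goes on to quantize $X_F$, we integrate over its $p$-adic points.

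Over a $p$-adic field $K$, each rational point of $\orb$ has a class in $H^1(K,\Abar(\orb))$, given by a tuple of discriminants. The stringy point count of $X_F$ is a weighted sum of the volumes of these classes. Mirror symmetry for all $F$ follows from one statement: the volumes in types $B$ and $C$ are Fourier transforms of each other.

We show that this statement descends from an induced orbit to the inducing orbit. For this it is essential to treat all covers together, because induction changes the degree of a cover. The problem is thereby reduced to the \emph{triangular} pairs
\begin{equation}\label{eq:triangular}
\lambda^C=[2r,2r,2r-2,2r-2,\dots,2,2],\qquad
\lambda^B=[2r+1,2r-1,2r-1,\dots,1,1].
\end{equation}
These two orbits are quasi-distinguished and are Barbasch--Vogan dual to each other.

A triangular orbit is a limit of semisimple orbits whose centralizers are products of unitary groups. The non-standard fundamental lemma compares the stable integrals over these semisimple orbits in the two types. In type $C$, the semisimple orbit approaches every rational point of $\orb_C$ along one branch, and the Kottwitz sign of the branch is a character of $H^1(K,\Abar(\orb_C))$. In type $B$, it approaches the points of a single class along $2^r$ branches, all with sign $+1$. This exchange of characters and classes is the required Fourier transform.

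\subsection{Previous work}

The closest work is \cite{FRW24}. Besides the Richardson case and its ``seesaw'' relation between degrees, it contains partial results for other special orbits, and examples of covers that are not mirror to each other. Related dualities are studied for parabolic Hitchin systems in \cite{WWW24} and for Spaltenstein varieties in \cite{WW26}. The comparison of special pieces in types $B$ and $C$ is refined in \cite{AHS11}.

The use of $p$-adic volumes to compare Betti and stringy Hodge numbers is due to Batyrev \cite{Ba99} and Ito \cite{It04}. Groechenig, Wyss and Ziegler \cite{GWZ20} applied it to mirror symmetry for Higgs bundles. Inducing up to a triangular orbit is a device of Barbasch and Vogan \cite{BV85}.

Packets of rational nilpotent orbits governed by the canonical quotient were studied by Assem \cite{As98} and Waldspurger \cite{Wa01}, in connection with stability and ordinary endoscopy. Theorem \ref{thm:volumes} below is in the spirit of their results, although we do not use them. Our deepest input is the non-standard fundamental lemma, formulated by Waldspurger \cite{Wa08} and proved by Ng\^o \cite{Ng10}. We extend it to singular semisimple elements by an argument of Kottwitz \cite{Ko88}.

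\subsection{Main results}

Let $\orb$ be a special orbit of $G=\SO_{2n+1}$ or $\Sp_{2n}$. A subgroup $F\subset\Abar(\orb)$ determines a connected $G$-equivariant cover $\widetilde\orb_F\to\orb$ of degree $[\Abar(\orb):F]$. Put
\[ X_F(\orb)=\Spec\C[\widetilde\orb_F]. \]
For $F=\Abar(\orb)$ this is the normalization of $\overline\orb$. For a Springer dual pair, both canonical quotients are isomorphic to $\F_2^{\,r}$ for some $r$. Definition \ref{def:pairing} gives an explicit perfect pairing
\[ \Abar(\orb_C)\times\Abar(\orb_B)\longrightarrow\F_2. \]
We write $F^\perp$ for the annihilator of $F$.

\begin{Thm}\label{thm:main}
Let $(\orb_C,\orb_B)$ be any Springer dual pair of special orbits. For every subgroup $F\subset\Abar(\orb_C)$,
\[ \Est\bigl(X_F(\orb_C)\bigr)=\Est\bigl(X_{F^\perp}(\orb_B)\bigr). \]
The degrees of the two covers multiply to $|\Abar(\orb_C)|$.
\end{Thm}

In particular, the normalized closure of either orbit is mirror to the affinization of the $\Abar$-cover of the other.

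Let $P\subset G^+$ be a parabolic subgroup of a larger group of the same type, with Levi factor $\prod_i\GL_{k_i}\times G$ and nilradical $\fn$. The \emph{cover induced from $X_F(\orb)$} is the Stein factorization of the natural map $G^+\times^P(X_F(\orb)\times\fn)\to\g^+$.

\begin{Thm}\label{thm:induced}
Inducing $X_F(\orb_C)$ and $X_{F^\perp}(\orb_B)$ with the same integers $k_i$ produces another pair of the form in Theorem \ref{thm:main}.
\end{Thm}

Every $G$-equivariant cover of a rigid special orbit is some $\widetilde\orb_F$ (Remark \ref{rem:rigid}). Hence Theorem \ref{thm:main} applies to all these covers and to all covers induced from them. Inducing from zero orbits recovers the mirror pairs of Richardson orbits in \cite{FRW24}.

Now let $K$ be a finite extension of $\Q_p$ containing $\sqrt{-1}$, with $p$ odd. Let $\fo$ be its ring of integers and put $\Sigma=K^\times/K^{\times2}$. Each $y\in\orb(K)$ has a class $D(y)\in\Abar(\orb)\otimes\Sigma$, defined in Section \ref{subsec:disc}. Let $v(D)$ be the Liouville volume of the set of $y\in\orb(K)\cap\g(\fo)$ with $D(y)=D$. The tensor product of our pairing with the Hilbert symbol is a perfect pairing $\langle D,D'\rangle\in\{\pm1\}$.

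\begin{Thm}\label{thm:volumes}
Fix a Springer dual pair of special orbits. If $p$ is sufficiently large, then for every $D'\in\Abar(\orb_B)\otimes\Sigma$,
\begin{equation}\label{eq:fourier}
\sum_{D\in\Abar(\orb_C)\otimes\Sigma}\langle D,D'\rangle\,v_C(D)=2^r\,v_B(D').
\end{equation}
\end{Thm}

\subsection{Organization of the paper}

Section \ref{sec:prelim} describes both orbits of a dual pair by one sequence of integers, and defines the pairing and the discriminants. Section \ref{sec:induction} follows discriminants through induction. It proves Theorem \ref{thm:induced} and reduces Theorem \ref{thm:volumes} to triangular orbits, which are treated in Section \ref{sec:triangular}. Section \ref{sec:stringy} deduces Theorem \ref{thm:main} and gives examples.

\subsection{Notation and conventions}

Apart from residue fields, all fields contain $\Q(\sqrt{-1})$. Signs therefore never affect square classes. For $K$ as above, $\varpi$ is a uniformizer, $q$ is the order of the residue field, and $\fo$ has volume $1$. We have $|\Sigma|=4$, and the Hilbert symbol satisfies $(a,a)=(a,-1)=1$.

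Partitions are written $\lambda_1\geqslant\lambda_2\geqslant\cdots$ and are extended by zeros. We put $N_h(\lambda)=\lambda_1+\dots+\lambda_h$. The symbols $\orb$ and $\orb_x$ denote geometric orbits, so $\orb(K)$ is a finite union of $G(K)$-orbits.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic settings}\label{subsec:basic}

In type $C$, let $V$ be a symplectic space of dimension $2n$ and let $G=\Sp(V)$. In type $B$, let $V$ be the split quadratic space of dimension $2n+1$ and determinant $1$, and let $G=\SO(V)$. We denote the form on $V$ by $\langle\,,\rangle$. The standard self-dual lattice gives integral models of $G$ and $\g$ away from $2$.

Call an integer \emph{good} if it is even in type $C$, or odd in type $B$. Otherwise call it \emph{bad}.

Let $y\in\g(L)$ be nilpotent with partition $\lambda$, where $L$ is a field. Decomposing $V$ under an $\mathfrak{sl}_2$-triple gives vectors $g_1,g_2,\dots$ such that the $y^ag_i$ with $0\leqslant a<\lambda_i$ form a basis, and
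\begin{equation}\label{eq:normalform}
\langle y^ag_i,g_{i'}\rangle=0\quad\text{unless}\quad\lambda_i=\lambda_{i'}=a+1.
\end{equation}
Let $M_j$ be the span of the $g_i$ with $\lambda_i=j$. The form $\Phi_j=\langle y^{j-1}\cdot,\cdot\rangle$ on $M_j$ is nondegenerate. It is symmetric for good $j$ and alternating for bad $j$. The reductive centralizer of $y$ in the full isometry group of $V$ is the product of the isometry groups of the $\Phi_j$. For good $j$, write $\det_j$ for the determinant character of $\mathrm O(M_j)$.

\subsection{Special orbits and Springer duality}

We recall the standard parametrization; see \cite{AHS11}. Special representations of the Weyl group of type $B_n$ correspond to bipartitions $(\alpha;\beta)$ of $n$ with $\alpha_i+1\geqslant\beta_i\geqslant\alpha_{i+1}$. Put $(a_1,a_2,\dots)=(\alpha_1,\beta_1,\alpha_2,\beta_2,\dots)$ and
\[
\sigma_h=\begin{cases}a_h-a_{h+1}+1,&h\geqslant1\text{ odd},\\ a_h-a_{h+1},&h\geqslant2\text{ even}.\end{cases}
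\]
As $n$ varies, we obtain exactly the sequences $\sigma=(\sigma_h)_{h\geqslant1}$ of non-negative integers which have no two consecutive zeros and which agree with $(1,0,1,0,\dots)$ for large $h$. We set $\sigma_0=1$.

The Springer dual orbits attached to $\sigma$ have the following partitions.
\begin{itemize}
\item For $\lambda^C$, start from $(2a_1,2a_2,2a_3,\dots)$. For each odd $h$ with $\sigma_h=0$, replace entries $h$ and $h+1$ by their average.
\item For $\lambda^B$, start from $(2a_1+1,2a_2-1,2a_3+1,\dots)$. For each even $h$ with $\sigma_h=0$, replace entries $h$ and $h+1$ by their average.
\end{itemize}
In both types, these formulas show the following for $h\geqslant1$.
\begin{enumerate}
\item[(P1)] If $h$ is bad and $\sigma_h=0$, then $\lambda_h=\lambda_{h+1}$ is bad. If $h$ is bad and $\sigma_h>0$, then $\lambda_h$ and $\lambda_{h+1}$ are good and differ by $2\sigma_h-2$.
\item[(P2)] If $h$ is good, then $\sigma_h=0$ if and only if $\lambda_h$ and $\lambda_{h+1}$ are equal and good.
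\end{enumerate}
In type $B$ the part $\lambda_1$ is always good.

\subsection{Lusztig's canonical quotients}

Call $h\geqslant0$ a \emph{cut} if $\sigma_h>0$. Consecutive cuts differ by $1$ or $2$. Group the cuts into maximal runs with common difference $2$. These runs alternate in parity. The first contains $0$, and the last contains all large odd integers. We list them in increasing order as
\[ I_0,\ I_1,\ \dots,\ I_{2r+1}. \]
By (P1) and (P2), if $h>0$ is the smallest element of a run of good cuts, then $\lambda_h$ is good and $\lambda_h>\lambda_{h+1}$.

For a good cut $h$, let $\theta_h$ be the product of the characters $\det_j$ over the distinct good parts $j>0$ among $\lambda_1,\dots,\lambda_h$. By (P1), $\theta_h$ depends only on the run containing $h$. It is trivial for $h\in I_0$ in type $C$. It is trivial on the centralizer in $\SO(V)$ for $h\in I_{2r+1}$ in type $B$. The other good runs give independent characters.

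The description of the canonical quotient in \cite[Section 5]{So01}, recalled in \cite[Section 3.3]{Yu26}, says that these characters form a basis of the dual of $\Abar(\orb)$. Thus
\begin{align*}
\Abar(\orb_C)&=\{u:\{\text{even cuts}\}\to\F_2\mid u\text{ is constant on runs and }u(I_0)=0\},\\
\Abar(\orb_B)&=\{w:\{\text{odd cuts}\}\to\F_2\mid w\text{ is constant on runs and }w(I_{2r+1})=0\}.
\end{align*}

\begin{defi}\label{def:pairing}
For $u\in\Abar(\orb_C)$ and $w\in\Abar(\orb_B)$, put
\[ u\cdot w=\sum_{|h-h'|=1}u_hw_{h'}=\sum_{k=1}^r u(I_{2k})\bigl(w(I_{2k-1})+w(I_{2k+1})\bigr), \]
where $h$ runs over even cuts and $h'$ over odd cuts.
\end{defi}

The matrix of this pairing is unitriangular, so the pairing is perfect.

\subsection{Covers and discriminants}\label{subsec:disc}

For $y\in\orb(L)$ and a good cut $h$, put
\[ D_h(y)=\prod_j\det\Phi_j\ \in L^\times/L^{\times2}, \]
with $j$ running over the same parts as in $\theta_h$. In type $B$, the product over all good parts is $\det V=1$. Hence the $D_h(y)$ form an element $D(y)\in\Abar(\orb)\otimes(L^\times/L^{\times2})$. For a character $\theta$ of $\Abar(\orb)$, let $D_\theta(y)\in L^\times/L^{\times2}$ be its image under $\theta$.

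Choose $y_0\in\orb(\Q(\sqrt{-1}))$ for which every symmetric $\Phi_j$ is a sum of squares. We define $\widetilde\orb_F$ over $\Q(\sqrt{-1})$ as the quotient of $G$ by the preimage of $F$ in $G_{y_0}$.

\begin{Lem}\label{lem:fiber}
The fiber of $\widetilde\orb_F$ over $y\in\orb(L)$ is the $\Abar(\orb)/F$-torsor whose class is the image of $D(y)$. It has $[\Abar(\orb):F]$ rational points if $D(y)\in F\otimes(L^\times/L^{\times2})$, and none otherwise.
\end{Lem}

\begin{proof}
The fiber is obtained by pushing out the $G_{y_0}$-torsor of elements that carry $y_0$ to $y$. The pushout to $\mathrm O(M_j)$ is the torsor of isometries between the forms $\Phi_j$ of $y_0$ and of $y$. The determinant of the latter is the $\mu_2$-torsor with class $\det\Phi_j$.
\end{proof}

\subsection{Resolvents}

Discriminants can be read off from the resolvent. For $z\in\g(L)$ and $\mathbf v=(v_1,\dots,v_h)\in V^h$, put
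\[ R(T;z,\mathbf v)=\bigl(\langle(T-z)^{-1}v_a,v_b\rangle\bigr)_{1\leqslant a,b\leqslant h}. \]

\begin{Lem}\label{lem:resolvent}
\begin{enumerate}
\item Let $p_1,p_2,\dots$ be the invariant factors of $z$, with $p_{i+1}\mid p_i$. Every $m\times m$ minor of $R(T;z,\mathbf v)$ becomes a polynomial after multiplication by $p_1\cdots p_m$.
\item Let $y\in\orb(L)$, and let $h>0$ be a good cut with $\lambda_h>\lambda_{h+1}$. Let $E$ be any $h\times h$ matrix over $L[T]$. The coefficient of $T^{-N_h(\lambda)}$ in $\det(R(T;y,\mathbf v)+E)$ does not depend on $E$. It is nonzero for generic $\mathbf v$, and whenever it is nonzero its square class is $D_h(y)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (1) follows from the Smith normal form of $T-z$ and the Cauchy--Binet formula.

In (2), minors of size less than $h$ have poles of order less than $N_h(\lambda)$, by (1). So $E$ does not affect the coefficient. Write $v_a=\sum_iA_{ai}(y)g_i$ with polynomials $A_{ai}$. The adjoint of $y$ is $-y$, so \eqref{eq:normalform} gives
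\[ R(T;y,\mathbf v)\equiv A(T)\Bigl(\bigoplus_jT^{-j}\Phi_j\Bigr)A(-T)^{t}\pmod{L[T]}. \]
Expand the determinant by Cauchy--Binet. Since $\lambda_h>\lambda_{h+1}$, only the first $h$ rows and columns of the middle matrix contribute to the pole of order $N_h(\lambda)$. The coefficient is
\[ \det\bigl(A_{ai}(0)\bigr)_{a,i\leqslant h}^2\ \prod_{j\geqslant\lambda_h}\det\Phi_j. \]
The alternating forms $\Phi_j$ have square determinant, which proves the claim.
\end{proof}

\section{Induction of orbit covers}\label{sec:induction}

\subsection{A single step}\label{subsec:step}

Fix a type, a sequence $\sigma$ with orbit $\orb\subset\g$, and an integer $k\geqslant1$. Let $V^+=U\oplus V\oplus U^*$, where $U$ is isotropic of dimension $k$. Let $P\subset G^+$ be the stabilizer of $U$, with nilradical $\fn$. Consider the generalized Springer map
\[ \mu:G^+\times^P(\overline\orb\times\fn)\longrightarrow\overline{\orb^+}, \]
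where $\orb^+$ is the induced orbit.

The partition $\lambda^+$ of $\orb^+$ is obtained by adding $2$ to the first $k$ parts of $\lambda$ and taking the collapse \cite[Section 7.3]{CM93}. Comparing with the formulas above, we see that $\orb^+$ is attached to the sequence $\sigma^+$ obtained by adding $1$ to $\sigma_k$. There are two cases.
\begin{enumerate}
\item[(I)] \emph{Either $k$ is good or $\sigma_k>0$.} No collapse occurs. Restriction to the cuts of $\sigma$ is a surjection $\rho:\Abar(\orb^+)\to\Abar(\orb)$, which is bijective if $\sigma_k>0$.
\item[(II)] \emph{$k$ is bad and $\sigma_k=0$.} Then $\lambda^+_k=\lambda^+_{k+1}=\lambda_k+1$ is a good part of multiplicity exactly $2$. The good cuts do not change. There is an inclusion $\iota:\Abar(\orb)\to\Abar(\orb^+)$, whose image consists of the functions taking equal values at $k-1$ and $k+1$.
\end{enumerate}

If $\sigma_k>0$, both types are in case (I), and the maps $\rho$ preserve the pairing. If $\sigma_k=0$, one type is in case (I), the other is in case (II), and $r$ increases by $1$. In that situation
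\begin{equation}\label{eq:adjoint}
\rho\text{ and }\iota\text{ are adjoint for the pairings of }\sigma\text{ and }\sigma^+.
\end{equation}
Indeed, the only new terms in the pairing are the two that involve the cut $k$, and they cancel on the image of $\iota$.

\begin{Rem}\label{rem:rigid}
If $\orb$ is rigid, then $\sigma_k\leqslant1$ for all $k$, since otherwise we could subtract $1$ from $\sigma_k$. By (P1), the last occurrence of each good part is then in a good position. Hence $\Abar(\orb)$ is the full component group of the centralizer in $G$.
\end{Rem}

\begin{Prop}\label{prop:step}
Let $L$ be a field.
\begin{enumerate}
\item In case \textup{(I)}, $\mu$ has degree $1$. In case \textup{(II)}, it has degree $2$, and its fiber over $y\in\orb^+(L)$ is the $\mu_2$-torsor with class $D_{k-1}(y)D_{k+1}(y)$.
\item Let $x\in\orb(L)$. For $\xi$ in a Zariski dense open subset of $\fn$, the element $y=x+\xi$ satisfies $\rho(D(y))=D(x)$ in case \textup{(I)}, and $D(y)=\iota(D(x))$ in case \textup{(II)}.
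\end{enumerate}
\end{Prop}

\begin{proof}
\noindent\emph{Proof of (1).}
The fiber over $y$ consists of the isotropic $k$-planes $W\subset\ker y$ such that $y$ acts on $W^\perp/W$ by an element of $\overline\orb$. Over $\bar L$, the centralizer of $y$ acts transitively on this fiber \cite[Theorem 1.3]{LS79}.

In case (I), let $W$ be the span of the vectors $y^{\lambda_i^+-1}g_i$ for $i\leqslant k$. Passing to $W^\perp/W$ shortens the first $k$ Jordan blocks by $2$, so $W$ lies in the fiber. Since $\lambda_k^+>\lambda_{k+1}^+$, the centralizer fixes $W$.

In case (II), put $j=\lambda_k^+$. Let $W$ be the span of the same vectors for $i<k$, together with $y^{j-1}\ell$ for an isotropic line $\ell$ in the plane $M_j$. The first $k-1$ blocks are shortened by $2$ and the next two by $1$, so $W$ lies in the fiber. Its orbit under the centralizer is the set of the two isotropic lines of $M_j$. This is the torsor with class $\det\Phi_j=D_{k-1}(y)D_{k+1}(y)$.

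\smallskip
\noindent\emph{Proof of (2).}
In case (II), $U$ is a rational point of the fiber over $y$, so $D_{k-1}(y)=D_{k+1}(y)$. In both cases it therefore suffices to prove $D_h(y)=D_h(x)$ when $h>0$ is the smallest element of a good run of $\sigma$. Such an $h$ is also the smallest element of a run of $\sigma^+$. Thus Lemma \ref{lem:resolvent}(2) applies to both $x$ and $y$. Put $m=\min(h,k)$. Since $h\neq k$ in case (II), we have $N_h(\lambda^+)=N_h(\lambda)+2m$.

Let $A:U^*\to V$ and $B:U^*\to U$ be the components of $\xi$, and put $R_x=(T-x)^{-1}$. For $w,w'\in U^*$ and $v,v'\in V$, inversion of the block triangular matrix $T-y$ gives
\begin{align*}
\langle(T-y)^{-1}w,w'\rangle&=-T^{-2}\bigl(\langle R_xAw,Aw'\rangle-\langle Bw,w'\rangle\bigr),\\
\langle(T-y)^{-1}w,v\rangle&=T^{-1}\langle R_xAw,v\rangle,\\
\langle(T-y)^{-1}v,w\rangle&=-T^{-1}\langle R_xv,Aw\rangle,\\
\langle(T-y)^{-1}v,v'\rangle&=\langle R_xv,v'\rangle.
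\end{align*}
Take $\mathbf v=(w_1,\dots,w_m,v_{m+1},\dots,v_h)$ with linearly independent $w_a\in U^*$ and with $v_a\in V$. Put $\mathbf v'=(Aw_1,\dots,Aw_m,v_{m+1},\dots,v_h)$. Then
\[ \det R(T;y,\mathbf v)=(-T^2)^{-m}\det\bigl(R(T;x,\mathbf v')+E\bigr) \]
for a constant matrix $E$. For generic $A$ and $v_a$, the tuple $\mathbf v'$ is generic in $V^h$. Comparing the coefficients of $T^{-N_h(\lambda^+)}$ gives $D_h(y)=D_h(x)$.
\end{proof}

\subsection{Induced covers}

\begin{proof}[Proof of Theorem \ref{thm:induced}]
By induction in stages, it is enough to treat a single factor $\GL_k$. Fix a type. For $F\subset\Abar(\orb)$, put $F^+=\rho^{-1}(F)$ in case (I) and $F^+=\iota(F)$ in case (II). We claim that the induced cover is $X_{F^+}(\orb^+)$. Both varieties are normal and finite over $\overline{\orb^+}$, so it suffices to compare their function fields.

Let $L$ be the function field of $G^+\times^P(\orb\times\fn)$ over $\C$. The image of the generic point is $G^+(L)$-conjugate to an element $y=x+\xi$ with $\xi$ generic. By Proposition \ref{prop:step}(1), $L=\C(\orb^+)$ in case (I). In case (II), $L$ is obtained from $\C(\orb^+)$ by adjoining a square root of $D_{k-1}(y)D_{k+1}(y)$.

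By Lemma \ref{lem:fiber}, the function field of the induced cover is generated over $L$ by the square roots of $D_\theta(x)$, for $\theta$ trivial on $F$. By Proposition \ref{prop:step}(2), this is the field generated over $\C(\orb^+)$ by the square roots of $D_\theta(y)$, for $\theta$ trivial on $F^+$. This proves the claim.

Finally, $(F^+)^\perp=(F^\perp)^+$. This is clear if $\sigma_k>0$, and follows from \eqref{eq:adjoint} if $\sigma_k=0$.
\end{proof}

\subsection{Volumes}

Identify $\g$ with $\g^*$ by half the trace form, which is unimodular on $\g(\fo)$. An orbit of dimension $2d$ carries its symplectic form $\Omega$. Its $K$-points carry the Liouville measure $|\Omega^d/d!|$, which we use in all orbital integrals. The volumes $v(D)$ are finite by \cite{Ra72}. In the setting of Section \ref{subsec:step}, write $v^+$ for the volumes of $\orb^+$, and put
\[ \kappa=q^{-\dim G^+/P}\,|(G^+/P)(\F_q)|. \]
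By the Bruhat decomposition, $\kappa$ is the same in types $B$ and $C$.

\begin{Prop}\label{prop:volstep}
For $D\in\Abar(\orb)\otimes\Sigma$, we have
\[
\kappa\,v(D)=\begin{cases}\sum_{\rho(D^+)=D}v^+(D^+)&\text{in case \textup{(I)}},\\[2pt] 2\,v^+(\iota D)&\text{in case \textup{(II)}}.\end{cases}
\]
\end{Prop}

\begin{proof}
Let $Y=G^+\times^P(\orb\times\fn)$. It is the Hamiltonian reduction of $T^*G^+\times\orb$ by $P$, and its moment map is $\mu$. Over $\orb^+$, the map $\mu$ is \'etale and symplectic. Over the big cell $N^-\subset G^+/P$, the variety $Y$ is $T^*N^-\times\orb$. So its Liouville measure is the product of that of $\orb$ with the standard measures on $N^-$ and $\fn$.

Since $G^+(K)=G^+(\fo)P(K)$, the points of $Y(K)$ that map to $\g^+(\fo)$ form the set
\[ G^+(\fo)\times^{P(\fo)}\bigl((\orb(K)\cap\g(\fo))\times\fn(\fo)\bigr). \]
The base $(G^+/P)(\fo)$ has volume $\kappa$. Hence the subset on which the $\orb$-component has class $D$ has volume $\kappa\,v(D)$.

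We can also compute this volume by pushing forward along $\mu$. By Proposition \ref{prop:step}, up to sets of measure zero the subset maps bijectively onto $\{\rho(D(y))=D\}$ in case (I). In case (II) it maps two-to-one onto $\{D(y)=\iota D\}$.
\end{proof}

\begin{Cor}\label{cor:reduction}
Theorem \ref{thm:volumes} follows from its special case for the triangular pairs \eqref{eq:triangular}.
\end{Cor}

\begin{proof}
The group $\Abar\otimes\Sigma$ has order $4^r$. By Fourier inversion, \eqref{eq:fourier} is therefore equivalent to the same identity with $B$ and $C$ interchanged.

If $\sigma_k>0$, Proposition \ref{prop:volstep} shows that \eqref{eq:fourier} holds for $\sigma$ if and only if it holds for $\sigma^+$.

Suppose that $\sigma_k=0$ and that \eqref{eq:fourier} holds for $\sigma^+$. By the symmetry just noted, we may assume that type $C$ is in case (I). Using \eqref{eq:adjoint}, we obtain
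\[
\kappa\sum_D\langle D,D'\rangle v_C(D)=\sum_{D^+}\langle D^+,\iota D'\rangle v_C^+(D^+)=2^{r+1}v_B^+(\iota D')=\kappa\,2^rv_B(D').
\]
So \eqref{eq:fourier} holds for $\sigma$.

Given any $\sigma$, choose $m$ such that $\sigma$ agrees with $(1,0,1,0,\dots)$ beyond position $2m$. Replace each zero among $\sigma_1,\dots,\sigma_{2m}$ by $1$. It suffices to prove \eqref{eq:fourier} for the new sequence. Lowering positive entries to $1$ does not affect the validity of \eqref{eq:fourier}, so we may assume that $\sigma_1=\dots=\sigma_{2m}=1$. This sequence gives \eqref{eq:triangular} with $r=m$.
\end{proof}

\section{Triangular orbits}\label{sec:triangular}

\subsection{The non-standard fundamental lemma}

For a connected reductive group $M$ over $K$ with quasi-split inner form $M^*$, the Kottwitz sign is $e(M)=(-1)^{\operatorname{rk}_KM^*-\operatorname{rk}_KM}$. For semisimple $z\in\g(K)$, let $e(z)$ be the Kottwitz sign of its centralizer. For semisimple $s\in\g(K)$ and $f\in C_c^\infty(\g(K))$, put
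\[ J_s(f)=\int_{\orb_s(K)}e(z)f(z)\,dz. \]
We say that semisimple elements $s_B\in\fso_{2n+1}(K)$ and $s_C\in\fsp_{2n}(K)$ \emph{match} if
\[ \det(T-s_B)=T\det(T-s_C). \]
Write $\mathbf 1$ for the characteristic function of $\g(\fo)$ in either type.

\begin{Thm}[{\cite[Th\'eor\`eme 1.12.7]{Ng10}}]\label{thm:FL}
Suppose that $p$ is large in terms of $n$. If $s_B$ and $s_C$ are matching regular semisimple elements, then $J_{s_B}(\mathbf 1)=J_{s_C}(\mathbf 1)$.
\end{Thm}

Ng\^o proves this in equal characteristic, and it passes to $p$-adic fields by \cite{CHL11}; see also \cite{Wa08}. The usual statement normalizes $G(\fo)$ to have volume $1$ and uses corresponding measures on the centralizer tori. Changing to Liouville measures multiplies both sides by the same number. Indeed, the two groups have equally many points over $\F_q$, and their roots agree up to factors of $2$.

We shall use germ expansions in the following form \cite[Sections 17 and 27]{Ko05}. If all nilpotent orbital integrals of $f$ vanish, then $f$ is a sum of functions of the form $f_1-f_1\circ\Ad(g)$ and a function vanishing on the nilpotent cone. For a nilpotent $G(K)$-orbit $c$ of dimension $2d_c$, let $\mu_c$ be its Liouville measure. By homogeneity it follows that, for any semisimple $s$ with $\dim\orb_s=2d$, there are constants $\gamma_c$ such that
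\begin{equation}\label{eq:germ}
J_{ts}(f)=\sum_c\gamma_c\,|t|^{d-d_c}\mu_c(f)
\end{equation}
for all small $t$, depending on $f$. Here and below, $t$ runs through the powers of $\varpi^2$.

Apply this to a group $M$ and a regular elliptic element $\zeta$ of the derived algebra of $\fm$. Then the coefficient of the zero orbit is
\begin{equation}\label{eq:rogawski}
\gamma_0=e(M)\,c(M^*,\zeta),\qquad c(M^*,\zeta)\neq0,
\end{equation}
where $c(M^*,\zeta)$ depends only on $M^*$, on the invariant form, and on the stable class of $\zeta$. This is Rogawski's formula \cite{Ro81}, combined with the comparison of inner forms in \cite[Sections 1 and 3]{Ko88}.

From now on $n=r(r+1)$. Choose distinct $b_1,\dots,b_r\in K^\times$, in arbitrarily prescribed square classes, and put $E_k=K[T]/(T^2-b_k)$. Let $s_C$ and $s_B$ be matching semisimple elements with
\[ \det(T-s_C)=\prod_{k=1}^r(T^2-b_k)^{2k}. \]
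Such elements are obtained from split hermitian spaces of dimension $2k$ over the $E_k$. In either type, the centralizer of a rational point $z\in\orb_s(K)$ is a product of unitary groups of the spaces $\ker(z^2-b_k)$. It is therefore an inner form of the same quasi-split group $M^*=\prod_k\mathrm U_{2k}(E_k/K)$.

\begin{Prop}\label{prop:singular}
For large $p$ and every $t$, we have $J_{ts_B}(\mathbf 1)=J_{ts_C}(\mathbf 1)$.
\end{Prop}

\begin{proof}
We follow \cite[Section 3]{Ko88}. After rescaling the $b_k$, we may take $t=1$. Choose a regular elliptic element $\zeta$ of the derived algebra of $\fm^*$. It transfers to every inner form of $M^*$.

In either type, let $s_a$ represent the $G(K)$-orbits in $\orb_s(K)$. Let $M_a$ be their centralizers, and let $\zeta_a\in\fm_a(K)$ be transfers of $\zeta$. For small $\epsilon$, the elements $s_a+\epsilon\zeta_a$ lie in one regular semisimple geometric orbit. This orbit fibers over $\orb_s$, and its fiber over $s_a$ is the geometric $M_a$-orbit of $s_a+\epsilon\zeta_a$. Its Liouville measure is the product of those of the base and the fiber, because
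\[ \bigl|\det\operatorname{ad}(s_a+\epsilon\zeta_a)|_{\g/\fm_a}\bigr|=\bigl|\det\operatorname{ad}(s_a)|_{\g/\fm_a}\bigr|. \]
Harish-Chandra descent now gives functions $f_a\in C_c^\infty(\fm_a(K))$ such that, for small $\epsilon$,
\[ J_{s+\epsilon\zeta}(\mathbf 1)=\sum_aJ^{M_a}_{\epsilon\zeta_a}(f_a),\qquad f_a(0)=\int_{G(K)\cdot s_a}\mathbf 1. \]
By \eqref{eq:germ}, the left side is a polynomial in $|\epsilon|$ for small powers $\epsilon$ of $\varpi^2$. The highest possible power of $|\epsilon|$ comes from the zero orbits. By \eqref{eq:rogawski}, its coefficient is
\[ c(M^*,\zeta)\sum_ae(M_a)f_a(0)=c(M^*,\zeta)\,J_s(\mathbf 1). \]
The regular elements constructed in the two types match, and the constant $c(M^*,\zeta)$ is the same for both. The proposition follows from Theorem \ref{thm:FL}.
\end{proof}

\subsection{Degeneration to the nilpotent cone}

Let $\orb$ be the triangular orbit of either type, and let $s=s_B$ or $s_C$ accordingly. For $y\in\orb(K)$, let $S$ be a Slodowy slice through $y$ defined over $K$. Put $Z_t=S\cap\orb_{ts}$. The contracting action on $S$ identifies the $K$-schemes $Z_t$ with each other and preserves Kottwitz signs. Hence
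\[ \nu(y)=\sum_{z\in Z_t(K)}e(z) \]
does not depend on $t$.

\begin{Lem}\label{lem:limit}
\begin{enumerate}
\item The set $Z_t(\bar K)$ has one element in type $C$ and $2^r$ elements in type $B$. Its elements tend to $y$ as $t\to0$.
\item For every $f\in C_c^\infty(\g(K))$, we have $\lim_{t\to0}J_{ts}(f)=\int_{\orb(K)}\nu(y)f(y)\,dy$.
\end{enumerate}
\end{Lem}

\begin{proof}
Over $\bar K$, let $P$ be a parabolic subgroup with Levi factor $G_s=\GL_2\times\GL_4\times\dots\times\GL_{2r}$ and nilradical $\fn$. Apply Section \ref{subsec:step} with $k=2,4,\dots,2r$, starting from $\sigma=(1,0,1,0,\dots)$. This shows that $G\times^P\fn$ maps onto $\overline\orb$, with degree $1$ in type $C$ and degree $2^r$ in type $B$.

Consider the proper map $G\times^P(\bar Ks+\fn)\to\g$. Its source is a smooth family over the line $\bar Ks$, with fiber $\orb_{ts}$ over $ts\neq0$. By transversality, the preimage of $S$ is \'etale over the line. It is also finite, because of the contracting action and because $S\cap\overline\orb=\{y\}$. This proves (1).

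Properness also shows that a function vanishing on $\overline\orb(K)$ vanishes on $\orb_{ts}(K)$ for small $t$. So only orbits $c\subset\overline\orb(K)$ occur in \eqref{eq:germ}. Since $\dim\orb=\dim\orb_s$, the limit in (2) exists and equals $\sum_{c\subset\orb(K)}\gamma_c\mu_c(f)$.

To compute $\gamma_c$, take $y\in c$. Choose a small analytic submanifold $W\ni1$ of $G(K)$ whose tangent space is complementary to $\g_y$. The action map $W\times S(K)\to\g(K)$ is a chart near $y$. In this chart $\overline\orb(K)$ is $W\times\{y\}$, and $\orb_{ts}(K)$ is $W\times Z_t(K)$ for small $t$. The symplectic form on $W\times\{z\}$ converges to that on $W\times\{y\}$ as $z\to y$. Testing with a function supported in the chart gives $\gamma_c=\nu(y)$.
\end{proof}

\subsection{Kottwitz signs}

Fix $y\in\orb(K)$. All its parts are good, so we can choose the vectors $g_i$ of Section \ref{subsec:basic} to diagonalize the forms $\Phi_j$. Then
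\begin{equation}\label{eq:diag}
\langle(T-y)^{-1}g_a,g_b\rangle=\delta_{ab}\,\phi_aT^{-\lambda_a},\qquad\phi_a\in K^\times,
\end{equation}
and $D_h(y)=\phi_1\cdots\phi_h$ for each good $h$ up to the number of parts. We define $S$ using an $\mathfrak{sl}_2$-triple that preserves each Jordan block.

Let $z\in Z_t(\bar K)$. Let $R(T)$ be the matrix $(\langle(T-z)^{-1}g_a,g_b\rangle)$, and let $\Delta_h$ be its leading principal minor of size $h$. In type $C$, the invariant factors of $z$ are
\[ p_{2j-1}=p_{2j}=\prod_{l\geqslant j}(T^2-t^2b_l). \]
In type $B$ they are the same, except that $p_1$ has an additional factor $T$. Put $P_h=p_1\cdots p_h$, and define
\[
Q_{2k}=\Delta_{2k}\prod_{l=1}^r(T^2-t^2b_l)^{2\min(k,l)}\ \text{ in both types},\qquad Q_{2k+1}=\Delta_{2k+1}P_{2k+1}\ \text{ in type }B.
\]

\begin{Lem}\label{lem:Q}
Each $Q_h$ is a polynomial in $T$. As $t\to0$, it converges to the constant $\phi_1\cdots\phi_h$.
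\end{Lem}

\begin{proof}
Lemma \ref{lem:resolvent}(1) shows that $Q_h$ is a polynomial, except that $Q_{2k}$ in type $B$ could have a simple pole at $0$. But in type $B$ we have
\begin{equation}\label{eq:skew}
R(-T)=-R(T)^t.
\end{equation}
So $Q_{2k}$ is an even function and has no such pole.

In every case, the factor multiplying $\Delta_h$ has degree $N_h(\lambda)$ and tends to $T^{N_h(\lambda)}$. Since $z\to y$, equation \eqref{eq:diag} gives $Q_h(T)\to\phi_1\cdots\phi_h$ for each $T\neq0$. The degrees are bounded, so the coefficients converge.
\end{proof}

\begin{Lem}\label{lem:sign}
For $z\in Z_t(K)$, we have $e(z)=\prod_{k=1}^r(b_k,\phi_1\cdots\phi_{2k})$.
\end{Lem}

\begin{proof}
We may take $t$ small. We compute the sign of the $k$-th unitary factor of the centralizer. If $b_k$ is a square, this factor is $\GL_{2k}$, and both its sign and the Hilbert symbol are $1$.

Otherwise put $\tau=t\sqrt{b_k}\in E_k$, and let $\pr$ be the projection of $V\otimes E_k$ onto the $\tau$-eigenspace of $z$. The factor is the unitary group of the form $H(v,v')=\langle\pr v,v'\rangle$ on $\ker(z^2-\tau^2)$. This space has dimension $2k$ over $E_k$. The form is hermitian in type $B$ and skew-hermitian in type $C$.

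A unitary group in an even number of variables has sign $+1$ exactly when it is quasi-split. Both $-1$ and $b_k$ are norms from $E_k$, so in either type the sign is $(b_k,\det H)$.

The resolvent of $z$ has a simple pole at $\tau$ with residue $\pr$. Hence
\[ Q_{2k}(\tau)=(2\tau)^{2k}\prod_{l\neq k}(\tau^2-t^2b_l)^{2\min(k,l)}\cdot\det\bigl(H(g_a,g_b)\bigr)_{a,b\leqslant2k}. \]
The right side lies in $K$, and the factor in front of the determinant is a norm. By Lemma \ref{lem:Q}, the left side tends to $\phi_1\cdots\phi_{2k}$. So the determinant is nonzero, and $\det H\equiv\phi_1\cdots\phi_{2k}$ modulo norms.
\end{proof}

\subsection{Rational branches}

\begin{Lem}\label{lem:branches}
In type $B$, the set $Z_t(K)$ has $2^r$ elements if $b_k=\phi_{2k}\phi_{2k+1}$ in $\Sigma$ for all $k$. Otherwise it is empty.
\end{Lem}

\begin{proof}
Take $t$ small and $z\in Z_t(\bar K)$, and fix $k$. For $a,b\in\{2k,2k+1\}$, let $m_{ab}(T)$ be $P_{2k}$ times the minor of $R(T)$ with rows $1,\dots,2k-1,a$ and columns $1,\dots,2k-1,b$. These are polynomials by Lemma \ref{lem:resolvent}(1).

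Since $P_{2k}$ is odd, \eqref{eq:skew} gives $m_{ab}(-T)=-m_{ba}(T)$. So the $2\times2$ matrix $m(0)$ is alternating. Let $\pi_k(z)=m_{2k,2k+1}(0)$ be its Pfaffian. Sylvester's determinant identity gives
\[ \det m(T)=P_{2k}^2\,\Delta_{2k-1}\Delta_{2k+1}=\frac{p_{2k}}{p_{2k+1}}\,Q_{2k-1}Q_{2k+1}=(T^2-t^2b_k)\,Q_{2k-1}Q_{2k+1}. \]
Setting $T=0$, we obtain
\begin{equation}\label{eq:pfaffian}
\pi_k(z)^2=-t^2b_k\,Q_{2k-1}(0)\,Q_{2k+1}(0),
\end{equation}
which is nonzero by Lemma \ref{lem:Q}.

Let $\varepsilon_l\in\mathrm O(V)$ act by $-1$ on the Jordan block of $y$ generated by $g_{2l}$, and by $1$ on the other blocks. Then $\Ad(\varepsilon_l)$ preserves $Z_t$. Applying it to $z$ changes the signs of row $2l$ and column $2l$ of $R(T)$. It therefore changes the sign of $\pi_l$ and fixes $\pi_k$ for $k\neq l$.

Thus the group $\F_2^{\,r}$ generated by the $\Ad(\varepsilon_l)$ acts freely on $Z_t(\bar K)$. By Lemma \ref{lem:limit}(1), it acts simply transitively. It follows that $\pi_k^2$ is constant on $Z_t(\bar K)$, so its value $c_k$ lies in $K^\times$. Moreover, $(\pi_1,\dots,\pi_r)$ is a Galois-equivariant bijection
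\[ Z_t(\bar K)\longrightarrow\prod_k\{\pm\sqrt{c_k}\}. \]
By \eqref{eq:pfaffian} and Lemma \ref{lem:Q}, the square class of $c_k$ is $b_k\phi_{2k}\phi_{2k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volumes}]
By Corollary \ref{cor:reduction}, we may assume that the pair is triangular. Its runs are $I_h=\{h\}$ for $h\leqslant2r$, followed by the infinite run. Let $D'=(D'_1,D'_3,\dots,D'_{2r+1})$ with $D'_{2r+1}=1$. Choose $b_k$ in the class $D'_{2k-1}D'_{2k+1}$. Then
\[ \langle D,D'\rangle=\prod_{k=1}^r(D_{2k},b_k). \]

In type $C$, the unique point of $Z_t$ is rational. Lemma \ref{lem:sign} gives $\nu(y)=\langle D(y),D'\rangle$.

In type $B$, Lemma \ref{lem:branches} gives $\nu(y)=0$ unless $D(y)=D'$. Suppose that $D(y)=D'$. By Lemma \ref{lem:sign} and the identity $(a,a)=1$, each of the $2^r$ rational points has sign
\[ \prod_{k=1}^r(\phi_{2k}\phi_{2k+1},\,\phi_1\cdots\phi_{2k})=\prod_{1\leqslant i<j\leqslant2r+1}(\phi_i,\phi_j). \]
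The quadratic space $V$ is the orthogonal sum of the diagonal form with entries $\phi_1,\dots,\phi_{2r+1}$ and hyperbolic planes. Each hyperbolic plane is a sum of two squares. So this product is the Hasse invariant of $V$, which is $1$. Hence $\nu(y)=2^r$.

Now let $t\to0$ in Proposition \ref{prop:singular} and apply Lemma \ref{lem:limit}(2). The result is \eqref{eq:fourier}.
\end{proof}

\section{Mirror symmetry}\label{sec:stringy}

\subsection{Stringy \texorpdfstring{$E$}{E}-functions}

The variety $X=X_F(\orb)$ has symplectic singularities \cite[Lemma 2.5]{Lo21}. In particular, it has canonical Gorenstein singularities, and $\Omega^d$ generates its canonical sheaf, where $2d=\dim X$.

Choose a log resolution $Y\to X$ over $\Q(\sqrt{-1})$. Let $Y_j$ be its exceptional divisors, and let $n_j\geqslant0$ be the order of vanishing of $\Omega^d$ along $Y_j$. For a set $J$ of indices, let $Y_J^\circ$ be the locus of points that lie on $Y_j$ exactly for $j\in J$. By definition \cite{Ba98},
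\[ \Est(X)=\sum_JE(Y_J^\circ;u,v)\prod_{j\in J}\frac{uv-1}{(uv)^{n_j+1}-1}, \]
where $E$ is the Hodge--Deligne polynomial.

Spread these data out over $\Z[\sqrt{-1},1/N]$, with $N$ sufficiently divisible. The standard computation of a $p$-adic integral on a log resolution (see \cite{It04}) gives, for $p\nmid N$,
\begin{equation}\label{eq:denef}
q^{2d}\vol X(\fo)=\sum_J|Y_J^\circ(\F_q)|\prod_{j\in J}\frac{q-1}{q^{n_j+1}-1}.
\end{equation}

We also use the following theorem \cite{Ka08}. Suppose that two separated schemes of finite type over a finitely generated subring $\Lambda\subset\C$ have equally many points for every homomorphism from $\Lambda$ to a finite field. Then their complexifications have the same Hodge--Deligne polynomial.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $X_F(\orb)\to\overline\orb$ is finite. So a point of $\widetilde\orb_F(K)$ is integral exactly when its image lies in $\g(\fo)$. The complement of $\widetilde\orb_F$ has measure zero. By Lemma \ref{lem:fiber},
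\[ \vol X_F(\orb)(\fo)=[\Abar(\orb):F]\sum_{D\in F\otimes\Sigma}v(D). \]

Sum \eqref{eq:fourier} over $D'\in F^\perp\otimes\Sigma$. This group has order $|F^\perp|^2$ and annihilator $F\otimes\Sigma$. We obtain
\[ |F^\perp|^2\sum_{D\in F\otimes\Sigma}v_C(D)=2^r\sum_{D'\in F^\perp\otimes\Sigma}v_B(D'). \]
The degrees of the two covers are $[\Abar(\orb_C):F]=|F^\perp|$ and $[\Abar(\orb_B):F^\perp]=2^r/|F^\perp|$. Their product is $2^r$. Dividing the last identity by $|F^\perp|$ gives
\[ \vol X_F(\orb_C)(\fo)=\vol X_{F^\perp}(\orb_B)(\fo). \]

The two varieties have the same dimension. After enlarging $N$, the right sides of \eqref{eq:denef} for them therefore agree over every finite field receiving a homomorphism from $\Z[\sqrt{-1},1/N]$. Multiply both by the product of the numbers $|\mathbb P^{n_j}(\F_q)|$, taken over the exceptional divisors of both resolutions. Each side becomes the number of points of a disjoint union of products of strata and projective spaces. These two schemes have the same Hodge--Deligne polynomial by \cite{Ka08}. Dividing by the product of the $E(\mathbb P^{n_j})$ proves the theorem.
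\end{proof}

\begin{Rem}
Theorem \ref{thm:volumes} also gives a duality between individual sectors. Let $\eta\in\fo^\times$ be a non-square. For $u\in\Abar(\orb_C)$ and $w\in\Abar(\orb_B)$, put
\begin{align*}
V_C(u,w)&=\sum_{u'}(-1)^{u'\cdot w}\,v_C(u\otimes\varpi+u'\otimes\eta),\\
V_B(w,u)&=\sum_{w'}(-1)^{u\cdot w'}\,v_B(w\otimes\varpi+w'\otimes\eta).
\end{align*}
The first argument records ramification, and the second is a character evaluated on Frobenius. Since $(\varpi,\eta)=-1$ and $(\varpi,\varpi)=(\eta,\eta)=1$, equation \eqref{eq:fourier} is equivalent to $V_C(u,w)=V_B(w,u)$. Thus Springer duality exchanges twisted sectors with characters, as in the mirror symmetry for Higgs bundles proved in \cite{GWZ20}.
\end{Rem}

\subsection{Examples}

\begin{Ex}
Let $\lambda^C=[2^2,1^{2n-4}]$ and $\lambda^B=[3,1^{2n-2}]$, so that $r=1$. For $F=0$, the two varieties have crepant resolutions by the cotangent bundles of $\mathbb P^{2n-1}$ and of a quadric of the same dimension.

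For $F=\Abar(\orb_C)$, the theorem compares $\overline\orb_C$ with the closure of the minimal orbit of $\fso_{2n+2}$. This case can be checked directly. Write $q=uv$.

The first variety is resolved by the bundle of binary quadratic forms over the Grassmannian of isotropic planes in $\C^{2n}$. The discriminant divisor has discrepancy $n-2$. Blowing up the zero section gives a log resolution, with one more divisor of discrepancy $2n-2$. The second variety is resolved by blowing up the origin, with discrepancy $2n-2$. Both computations give
\[ \Est=\frac{q^{2n-1}(q^{n+1}-1)(q^{n-1}+1)(q^{2n}-1)}{(q^2-1)(q^{2n-1}-1)}. \]
\end{Ex}

\begin{Ex}
Take the runs $\{0\}$, $\{1,3\}$, $\{4,6\}$, $\{7,9\}$, $\{10,12\}$ and $\{13,15,\dots\}$. Then
\[ \lambda^C=[4^4,3^2,2^4,1^2]\ \text{ in }\fsp_{32},\qquad\lambda^B=[5,4^2,3^4,2^2,1^4]\ \text{ in }\fso_{33}. \]
Both orbits are rigid, and $r=2$. The pairing is $u\cdot w=u_4(w_1+w_7)+u_{10}w_7$.

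Theorem \ref{thm:main} matches the five equivariant covers of $\orb_C$ with the five equivariant covers of $\orb_B$. The covers of degree $1$ and $4$ are exchanged. The double covers of $\orb_C$ defined by $\theta_4$, $\theta_{10}$ and $\theta_4\theta_{10}$ are mirror to the double covers of $\orb_B$ defined by $\theta_7$, $\theta_1\theta_7$ and $\theta_1$, respectively.
\end{Ex}

\begin{thebibliography}{WWW24}

\bibitem[AHS11]{AHS11} P.~Achar, A.~Henderson and E.~Sommers, \emph{Pieces of nilpotent cones for classical groups}, Represent. Theory \textbf{15} (2011), 584--616.

\bibitem[As98]{As98} M.~Assem, \emph{On stability and endoscopic transfer of unipotent orbital integrals on $p$-adic symplectic groups}, Mem. Amer. Math. Soc. \textbf{134} (1998), no.~635.

\bibitem[BV85]{BV85} D.~Barbasch and D.~Vogan, \emph{Unipotent representations of complex semisimple groups}, Ann. of Math. \textbf{121} (1985), 41--110.

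\bibitem[Ba98]{Ba98} V.~Batyrev, \emph{Stringy Hodge numbers of varieties with Gorenstein canonical singularities}, in: Integrable systems and algebraic geometry, World Scientific, 1998, 1--32.

\bibitem[Ba99]{Ba99} V.~Batyrev, \emph{Birational Calabi--Yau $n$-folds have equal Betti numbers}, in: New trends in algebraic geometry, Cambridge Univ. Press, 1999, 1--11.

\bibitem[CHL11]{CHL11} R.~Cluckers, T.~Hales and F.~Loeser, \emph{Transfer principle for the fundamental lemma}, in: On the stabilization of the trace formula, International Press, 2011, 309--347.

\bibitem[CM93]{CM93} D.~Collingwood and W.~McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[FRW24]{FRW24} B.~Fu, Y.~Ruan and Y.~Wen, \emph{Mirror symmetry for special nilpotent orbit closures}, Sci. China Math. (2024); arXiv:2207.10533.

\bibitem[GWZ20]{GWZ20} M.~Groechenig, D.~Wyss and P.~Ziegler, \emph{Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration}, Invent. Math. \textbf{221} (2020), 505--596.

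\bibitem[GW10]{GW10} S.~Gukov and E.~Witten, \emph{Rigid surface operators}, Adv. Theor. Math. Phys. \textbf{14} (2010), 87--178.

\bibitem[It04]{It04} T.~Ito, \emph{Stringy Hodge numbers and $p$-adic Hodge theory}, Compos. Math. \textbf{140} (2004), 1499--1517.

\bibitem[JLSY26]{JLSY26} D.~Juteau, P.~Levy, E.~Sommers and S.~Yu, \emph{Lusztig's special pieces conjecture}, arXiv:2607.15406.

\bibitem[Ka08]{Ka08} N.~Katz, \emph{$E$-polynomials, zeta-equivalence, and polynomial-count varieties}, appendix to T.~Hausel and F.~Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. \textbf{174} (2008), 555--624.

\bibitem[Ko88]{Ko88} R.~Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. \textbf{127} (1988), 629--646.

\bibitem[Ko05]{Ko05} R.~Kottwitz, \emph{Harmonic analysis on reductive $p$-adic groups and Lie algebras}, in: Harmonic analysis, the trace formula, and Shimura varieties, Clay Math. Proc. \textbf{4}, 2005, 393--522.

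\bibitem[Lo21]{Lo21} I.~Losev, \emph{Harish-Chandra bimodules over quantized symplectic singularities}, Transform. Groups \textbf{26} (2021), 565--600.

\bibitem[Lu97]{Lu97} G.~Lusztig, \emph{Notes on unipotent classes}, Asian J. Math. \textbf{1} (1997), 194--207.

\bibitem[LS79]{LS79} G.~Lusztig and N.~Spaltenstein, \emph{Induced unipotent classes}, J. London Math. Soc. \textbf{19} (1979), 41--52.

\bibitem[Ng10]{Ng10} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{111} (2010), 1--169.

\bibitem[Ra72]{Ra72} R.~Ranga Rao, \emph{Orbital integrals in reductive groups}, Ann. of Math. \textbf{96} (1972), 505--510.

\bibitem[Ro81]{Ro81} J.~Rogawski, \emph{An application of the building to orbital integrals}, Compos. Math. \textbf{42} (1981), 417--423.

\bibitem[So01]{So01} E.~Sommers, \emph{Lusztig's canonical quotient and generalized duality}, J. Algebra \textbf{243} (2001), 790--812.

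\bibitem[Wa01]{Wa01} J.-L.~Waldspurger, \emph{Int\'egrales orbitales nilpotentes et endoscopie pour les groupes classiques non ramifi\'es}, Ast\'erisque \textbf{269} (2001).

\bibitem[Wa08]{Wa08} J.-L.~Waldspurger, \emph{L'endoscopie tordue n'est pas si tordue}, Mem. Amer. Math. Soc. \textbf{194} (2008), no.~908.

\bibitem[WWW24]{WWW24} B.~Wang, X.~Wen and Y.~Wen, \emph{Springer correspondence and mirror symmetries for parabolic Hitchin systems}, preprint, 2024.

\bibitem[WW26]{WW26} X.~Wen and Y.~Wen, \emph{Spaltenstein varieties associated with pseudo-polarizations}, arXiv:2602.08637.

\bibitem[Yu26]{Yu26} S.~Yu, \emph{Special unipotent representations and the coadjoint orbit method}, arXiv:2607.20144.

\end{thebibliography}

\end{document}
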